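\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\def\proof{\noindent {\bf Proof.}\quad}
\def\Qed{\hfill$\square$\medskip}
\def\rp{\mathrm{rank}_{+}}
\def\rb{\mathrm{rank}_{\mathrm{bin}}}
\def\E{\mathbb{E}}

\begin{document}
\title{Biclique Partitions of Kronecker Products\\ and Direct Sum Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The {\it binary rank} of a 0/1 matrix is the least number of bicliques
that partition the edges of its bipartite graph, and the
{\it nonnegative rank} is its relaxation to nonnegative rank-one summands.
If one of these ranks equals $r$ on a matrix $A$, then it lies between
$r$ and $r^2$ on the Kronecker square $A\otimes A$.
We construct 0/1 matrices for which it is $r^{1+o(1)}$, for both ranks
at once. Thus multiplicativity fails by the largest possible exponent.

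The construction also shows that
(i) the AND of two independent instances of a total function can have
the same unambiguous communication complexity as one instance, up to a
factor $1+o(1)$, and
(ii) for every fixed $k$, the $k$-th Kronecker power of a matrix of
nonnegative rank $r$ can have nonnegative rank $r^{1+o(1)}$, so that
the nonnegative rank is not bounded by any polynomial in the asymptotic
nonnegative rank.

{\bf keywords} biclique partition, binary rank, nonnegative rank,
Kronecker product, direct sum
\end{abstract}

\section{Introduction}
Let $M$ be a matrix with nonnegative entries.
Its {\it nonnegative rank} $\rp(M)$ is the least number of nonnegative
rank-one matrices whose sum is $M$.
If $M$ is a 0/1 matrix and the summands must be 0/1 matrices as well,
we obtain the {\it binary rank} $\rb(M)\geq \rp(M)$.
This is the biclique partition number of the bipartite graph of $M$.
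The two ranks govern unambiguous communication complexity and the size of
extended formulations, respectively \cite{Yan91}; see also the
survey \cite{Par26}.

The ordinary rank is multiplicative under the Kronecker product.
For $\rho\in\{\rp,\rb\}$ and a nonzero matrix $A$, the obvious bounds are
only
\begin{equation}\label{eq:trivial}
\rho(A)\leq \rho(A\otimes A)\leq \rho(A)^2 .
\end{equation}
The question of multiplicativity was raised for the nonnegative rank in
\cite{BKLT13}, and for the binary rank by Watson \cite{Wat16}.
Vandaele, Gillis, Glineur and Tuyttens \cite{VGGT16} found a $4\times4$
matrix of nonnegative rank $4$ whose square has nonnegative rank $15$.
Ghosal and Karrenbauer \cite{GK25} showed by computation that the
fractional binary rank is not multiplicative.
Small examples of this kind do not tell us how large the loss can be,
because their lower bounds need not pass to Kronecker powers.
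We know of no earlier family of unbounded rank with
$\rho(A\otimes A)\leq\rho(A)^{2-c}$ for a constant $c>0$,
for either of the two ranks.

Our main result is that the {\it lower} bound in (\ref{eq:trivial}) gives
the right exponent. We construct 0/1 matrices $A$ with
\[
\rb(A\otimes A)\leq \rp(A)^{1+o(1)},
\]
which settles the question of the size of the loss for both ranks.

The result can be read as a failure of direct sum in communication
complexity (see \cite{KN97} for background).
If $A$ is the matrix of a Boolean function, then $A\otimes A$ is the
matrix of the AND of two independent instances.
For nondeterministic protocols, the possible saving per instance is
at most logarithmic in the input length \cite{FKNN95,KKN95}.
For deterministic protocols, Mackenzie and Saffidine \cite{MS25} refuted
the exact direct sum conjecture for total functions.
We show that for unambiguous protocols the second instance can be
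essentially free.

For the nonnegative rank the construction extends to any fixed number of
factors. The {\it asymptotic nonnegative rank} of $M$ is
$\inf_k \rp(M^{\otimes k})^{1/k}$; see \cite{CLT24}, and \cite{BJLP17}
for its approximate version.
We show that no polynomial in this quantity bounds $\rp(M)$.

The proof builds on several known ideas.
We use a variant of the pointer function of G\"o\"os, Pitassi and Watson
\cite{GPW18}. Lower bounds for the complement of such a function are due
to G\"o\"os, Jayram, Pitassi and Watson \cite{GJPW18}, and G\"o\"os, Kiefer
and Yuan \cite{GKY22} used them to show that the OR of two matrices of
small binary rank can have large nonnegative rank.
We pass from functions to matrices by lifting, as in \cite{CLRS16,GLMWZ16}.
These results lose constant factors in the exponent, and a factor of two
is the whole effect that we want to exhibit.
We therefore prove versions that are sharp in the exponent.
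Apart from standard facts about entropy, the proofs are self-contained.

\section{Kronecker Products of Small Rank}

We write $[n]=\{1,\ldots,n\}$ and $\bar z=1-z$.
The saving comes from the following example.
For $z_1,z_2,z_3,z_4\in\{0,1\}$, with indices modulo $4$,
\begin{equation}\label{eq:cycle}
(z_1\vee z_3)(z_2\vee z_4)
= z_1z_2z_3z_4+\sum_{i=1}^{4} z_i\,z_{i+1}\,\bar z_{i+2}.
\end{equation}
Indeed, the left side is $1$ exactly when two cyclically consecutive
variables are $1$. In that case either all four are $1$, or there is
exactly one maximal run of at least two ones, and its end determines $i$.
The five patterns are listed in Table \ref{tbl:cycle}.
They form the familiar pinwheel partition of a $3\times 3$ square.
Cyclic shifts of such a run pattern were also used to obtain disjoint
classes of bicliques by Shigeta and Amano \cite{SA15}.

\begin{table}[htbp]
\caption{The five patterns in (\ref{eq:cycle}). A dash marks a free
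variable. No pattern contains more than one $0$.}
\label{tbl:cycle}
\centering
$\begin{array}{|cccc|} \hline
z_1&z_2&z_3&z_4\\ \hline
1&1&0&-\\
-&1&1&0\\
0&-&1&1\\
1&0&-&1\\ \hline
1&1&1&1\\ \hline
\end{array}$
\end{table}

Writing $z_1\vee z_3=z_1+\bar z_1z_3$ uses one complemented variable per
summand, and (\ref{eq:cycle}) handles two ORs with the same number.
We will replace the variables by functions for which complementation
accounts for almost the entire cost.

\begin{theorem}\label{th:main}
For every $\varepsilon>0$ there are 0/1 matrices $A$ of arbitrarily large
nonnegative rank such that
\[
\rb(A\otimes A)\leq \rp(A)^{1+\varepsilon}.
\]
\end{theorem}

Let $\Sigma$ be a finite alphabet.
A {\it term of width $d$} on $\Sigma^N$ is the indicator function of the
set of strings with prescribed values in $d$ given coordinates.
For real functions $\mu,f$ on $\Sigma^N$ put
$\langle\mu,f\rangle=\sum_x\mu(x)f(x)$.
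We call $\mu$ a {\it $d$-pseudodistribution} if $\sum_x\mu(x)=1$ and
$\langle\mu,T\rangle\geq0$ for every term $T$ of width at most $d$.
We write $(f\otimes g)(x,x')=f(x)g(x')$.
A term on a product factors into terms of no larger width, so a tensor
product of $d$-pseudodistributions is again a $d$-pseudodistribution.

The proof of Theorem \ref{th:main} uses two lemmas.
The first gives a 0/1 function of small width whose ``expectation'' exceeds
$1$ under a pseudodistribution that looks genuine on any set containing
almost all of the coordinates.

\begin{lemma}\label{lem:pointer}
Let $t\geq4$, $w=\lceil t\ln(4t)\rceil$ and $h\geq w$ be integers, and let
$d=\lfloor(1-3/t)h^2\rfloor$.
There are an alphabet $\Sigma$ and a function
$F:\Sigma^{h^2}\to\{0,1\}$ such that
\begin{enumerate}
\item[(i)] $F$ is a sum of terms of width at most $(w+1)h$, and
\item[(ii)] $\langle\mu,F\rangle=1+1/t$ for some $d$-pseudodistribution $\mu$.
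\end{enumerate}
\end{lemma}

\proof
Arrange the coordinates as the cells of an $h\times h$ array.
Let $\mathcal W$ be the family of all $w$-subsets of $[h]$, and identify
$\mathcal W^h$ with a cyclic group $\Gamma$ of the same size.
A cell in row $i$ holds one bit for each $W\in\mathcal W$ containing $i$,
together with one element of $\Gamma$.
All cells have the same number of possible values, which defines $\Sigma$.

The contents of column $j$ encode a pair $(Z_j,\pi_j)$ with
$Z_j\subseteq\mathcal W$ and $\pi_j\in\mathcal W^h$.
We put $W\in Z_j$ if the $w$ bits for $W$ in this column have odd sum,
and $\pi_j$ is the sum of the $h$ group elements in this column.
The list of all these pairs is the {\it state} of the input.
Define $F=1$ if there is a column $j$ such that
\begin{equation}\label{eq:F}
Z_j=\emptyset \quad\mbox{and}\quad
\pi_j(j')\in Z_{j'}\ \mbox{ for all } j'\neq j .
\end{equation}
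At most one column can satisfy (\ref{eq:F}).
For a fixed $j$, the condition is decided by reading column $j$ and then
$w$ cells in each other column.
The accepting leaves of these $h$ decision trees give (i).

For (ii), we define distributions on states.
Each is turned into a distribution on inputs by choosing an input
uniformly among those with the sampled state.
\begin{itemize}
\item Under $\mu_0$, we have $Z_j=\{W_j\}$ for all $j$, where all $W_j$ and
all $\pi_j$ are uniform and independent.
\item For $j\in[h]$, the distribution $\mu_j$ is obtained from $\mu_0$ by
resetting $Z_j=\emptyset$ and $\pi_j=(W_1,\ldots,W_h)$.
\item For $j\in[h]$, the distribution $\nu_j$ is obtained from $\mu_0$ by
resetting $Z_j$ to the set of values of $2t$ fresh independent uniform draws
from $\mathcal W$.
\end{itemize}
Put
\begin{equation}\label{eq:mu}
\mu=\frac1h\sum_{j=1}^{h}
\left[\Bigl(1+\frac1t\Bigr)\mu_j+\frac1t\,\nu_j\right]-\frac2t\,\mu_0 .
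\end{equation}
Its total mass is $1$.
We have $F=1$ under each $\mu_j$ with $j\geq1$, while $F=0$ under $\mu_0$
and each $\nu_j$, where no $Z_{j'}$ is empty.
Hence $\langle\mu,F\rangle=1+1/t$.

It remains to show that $\langle\mu,T\rangle\geq0$ for a term $T$ on a set
$Q$ of at most $d$ cells.
Let $Q_j\subseteq[h]$ be the set of rows that $Q$ uses in column $j$.
The {\it visible part} of a state consists of the sets
$\{W\in Z_j\mid W\subseteq Q_j\}$ for all $j$, and of $\pi_j$ for those $j$
with $Q_j=[h]$.
Given the state, the summands of the different sums are independent, and
any proper subset of the summands of one sum is uniformly distributed.
Thus the conditional probability that $T=1$ depends only on the visible part.
It therefore suffices to prove $\mu(V)\geq0$ for every value $V$ of the
visible part.
This is clear from (\ref{eq:mu}) if $\mu_0(V)=0$, so assume $\mu_0(V)>0$.

Call column $j$ {\it light} if $|Q_j|\leq(1-1/t)h$.
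Since $(1-2/t)(1-1/t)h^2>d$, at least $2h/t$ columns are light.
In a light column $j$ the pointer $\pi_j$ is not visible, and the fraction
$\beta$ of the sets $W\in\mathcal W$ contained in $Q_j$ satisfies
\[
\beta\leq(1-1/t)^w\leq \frac1{4t}.
\]
Under each of $\mu_0$, $\mu_j$ and $\nu_j$, the visible part of column $j$
is independent of the other columns, and the other columns have the same
joint distribution in all three cases.
As $\mu_0(V)>0$, the value $V$ shows at most one member of $Z_j$.
If it shows none, then $\mu_j(V)\geq\mu_0(V)$.
Suppose that it shows one member $W$.
Column $j$ looks like this with probability $1/|\mathcal W|$ under $\mu_0$.
It also looks like this under $\nu_j$ whenever exactly one draw equals $W$
and none of the other draws is contained in $Q_j$. Hence
\[
\frac{\nu_j(V)}{\mu_0(V)}\geq 2t(1-\beta)^{2t-1}\geq 2t(1-2t\beta)\geq t .
\]
In both cases, the $j$-th bracket in (\ref{eq:mu}) gives $V$ a mass of at
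least $\mu_0(V)$.
The brackets of the other columns are nonnegative, so
\[
\mu(V)\geq \frac1h\cdot\frac{2h}{t}\,\mu_0(V)-\frac2t\,\mu_0(V)=0 .
\]
\Qed

The second lemma turns functions into matrices.
For $f:\Sigma^N\to\mathbb R_{\geq0}$ and an integer $q$, let $M_q(f)$ be the
matrix with rows $p\in[q]^N$, columns $y\in\Sigma^{[N]\times[q]}$ and entries
\[
M_q(f)_{p,y}=f(y_p),\qquad\mbox{where } y_p=(y_{1,p_1},\ldots,y_{N,p_N}).
\]
Up to the order of rows and columns,
$M_q(f)\otimes M_q(g)=M_q(f\otimes g)$.
The proof below follows the entropy argument of \cite{CLRS16}.
We combine it with a sunflower bound to obtain the exact exponent;
sunflowers were used for lifting in \cite{LMMPZ22}.

\begin{lemma}\label{lem:lift}
Fix $f:\Sigma^N\to\mathbb R_{\geq0}$ and an integer $d\geq 0$, and let $q\to\infty$.
\begin{enumerate}
\item[(i)] If $f$ is a nonnegative linear combination of terms of width at
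most $d$, then $\rp(M_q(f))=O(q^d)$.
If $f$ is 0/1-valued and is a sum of such terms, then $\rb(M_q(f))=O(q^d)$.
\item[(ii)] If $\langle\mu,f\rangle<0$ for some $d$-pseudodistribution $\mu$,
then $\rp(M_q(f))=\Omega\bigl((q/\log q)^{d+1}\bigr)$.
\end{enumerate}
\end{lemma}

\proof
Let $T$ be a term on a set $I$ of coordinates.
Grouping the rows of $M_q(T)$ according to $(p_i)_{i\in I}$ writes it as a
sum of $q^{|I|}$ 0/1 matrices of rank one.
The number of terms does not depend on $q$, so (i) follows.

For (ii), note that $d<N$, since otherwise $\mu\geq0$.
Scale $f$ so that $\max f=1$, and put
\[
\delta=-\langle\mu,f\rangle>0,\qquad \psi=|\Sigma|^N\mu,\qquad
\Lambda=\max|\psi| .
\]
Let $R=\rp(M_q(f))\leq q^N$, and write
$f(y_p)=\sum_{s=1}^R u_s(p)v_s(y)$ with $u_s,v_s\geq0$.
We normalize so that $\E_y v_s(y)=1$, where $y$ is a uniform column.
Averaging over $y$ gives $\sum_s u_s(p)\leq1$ for each row $p$.
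Define
\[
\phi_s(p)=\E_y\bigl[v_s(y)\psi(y_p)\bigr].
\]
Then $|\phi_s(p)|\leq\Lambda$. Since $y_p$ is uniform in $\Sigma^N$, every
row $p$ satisfies
\begin{equation}\label{eq:neg}
\sum_{s=1}^R u_s(p)\phi_s(p)=\E_y\bigl[f(y_p)\psi(y_p)\bigr]=-\delta .
\end{equation}

Call $s$ {\it flat} if $\max v_s\leq q^{N+1}$.
If $s$ is not flat, then $u_s(p)\leq q^{-N-1}$ for all $p$, because
$u_s(p)v_s(y)\leq1$.
The indices that are not flat thus contribute at least
$-\Lambda/q\geq-\delta/3$ to (\ref{eq:neg}) when $q$ is large.
It follows from (\ref{eq:neg}) and $\sum_su_s(p)\leq 1$ that every row
belongs to
\[
P_s=\{p\mid \phi_s(p)<-\delta/3\}
\]
for some flat $s$. We now bound the size of such a set $P_s$.

Let $m=\lceil18\Lambda^2(N+1)\delta^{-2}\ln q\rceil$.
By a {\it sunflower} we mean $m$ rows that coincide on a set
$I\subseteq[N]$ with $|I|\leq d$ and are pairwise different in every
coordinate outside $I$.
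We claim that $P_s$ contains no sunflower.
Suppose that $p^{(1)},\ldots,p^{(m)}$ is one, and let $Y$ be a random column
with density $v_s$ relative to the uniform distribution.
Split the string $Y_{p^{(r)}}$ into its part $Y_0$ on $I$, which does not
depend on $r$, and its part $Y_r$ outside $I$.
The strings $Y_0,Y_1,\ldots,Y_m$ occupy disjoint positions of $Y$, and their
joint density is at most $q^{N+1}$.
With entropy measured in nats, this gives
\begin{eqnarray*}
\bigl(|I|+m(N-|I|)\bigr)\ln|\Sigma|-(N+1)\ln q
&\leq& H(Y_0,Y_1,\ldots,Y_m)\\
&\leq& |I|\ln|\Sigma|+\sum_{r=1}^m H(Y_r\mid Y_0).
\end{eqnarray*}
Hence, for some $r\in[m]$,
\[
(N-|I|)\ln|\Sigma|-H(Y_r\mid Y_0)\leq\frac{(N+1)\ln q}{m}
\leq\frac{\delta^2}{18\Lambda^2}.
\]
The left side is the relative entropy of $(Y_0,Y_r)$ with respect to
$(Y_0,U)$, where $U$ is uniform and independent of $Y_0$.
By Pinsker's inequality, these two distributions have $\ell_1$-distance at
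most $\delta/(3\Lambda)$.
Moreover $\E\,\psi(Y_0,U)\geq0$, since this is a nonnegative combination of
the numbers $\langle\mu,T\rangle$ for terms $T$ on $I$. Therefore
\[
\phi_s(p^{(r)})=\E\,\psi(Y_0,Y_r)\geq-\delta/3,
\]
contrary to $p^{(r)}\in P_s$. This proves the claim.

Next we show, by downward induction on $j=d+1,\ldots,0$, that at most
$(Nm)^{d+1-j}q^{N-d-1}$ rows of $P_s$ have prescribed values on a given set
$I$ of $j$ coordinates.
This is trivial for $j=d+1$.
For $j\leq d$, take a maximal collection of such rows that are pairwise
different in every coordinate outside $I$.
By the claim it has fewer than $m$ members.
By maximality, each row under consideration agrees with one of these
members in some coordinate outside $I$.
There are at most $Nm$ choices for the member and the coordinate, and the
induction hypothesis applies to each choice.

The case $j=0$ gives $|P_s|\leq(Nm)^{d+1}q^{N-d-1}$.
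Since these sets cover all $q^N$ rows, we conclude that
$R\geq(q/(Nm))^{d+1}$. As $m=O(\log q)$, this proves (ii).
\Qed

\noindent{\bf Proof of Theorem \ref{th:main}.}\quad
Choose $t\geq4$ with $1/(1-3/t)<1+\varepsilon$.
Let $h$ be large, and take $w$, $d$, $F$ and $\mu$ from
Lemma \ref{lem:pointer}.
For an integer $\ell\geq1$ put
\[
G=F^{\otimes\ell},\qquad \omega=\ell(w+1)h,\qquad
\kappa=\langle\mu^{\otimes\ell},G\rangle=(1+1/t)^\ell .
\]
The function $G$ is a sum of terms of width at most $\omega$.
For its complement, we split according to the first factor that vanishes:
\begin{equation}\label{eq:first}
1-G(x_1,\ldots,x_\ell)=\sum_{i=1}^{\ell}
F(x_1)\cdots F(x_{i-1})\bigl(1-F(x_i)\bigr).
\end{equation}
Like any 0/1 function of $h^2$ coordinates, $1-F$ is a sum of terms of
width $h^2$. So $1-G$ is a sum of terms of width at most $h^2+\omega$.

Now take $\ell=t$, so that $\kappa>2$, and define
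\[
f(x,x')=G(x)\vee G(x')=1-\bigl(1-G(x)\bigr)\bigl(1-G(x')\bigr),
\qquad A=M_q(f).
\]
We have $\langle\mu^{\otimes2\ell},f\rangle=1-(1-\kappa)^2<0$.
By Lemma \ref{lem:lift}(ii),
\begin{equation}\label{eq:lower}
\rp(A)=\Omega\bigl((q/\log q)^{d+1}\bigr).
\end{equation}

The function $f\otimes f$ is the left side of (\ref{eq:cycle}) with
$z_1,\ldots,z_4$ replaced by copies of $G$ on disjoint sets of coordinates.
Each summand on the right side has at most four factors, and at most one of
them is complemented.
Thus $f\otimes f$ is a sum of terms of width at most $h^2+4\omega$, and
Lemma \ref{lem:lift}(i) gives
\begin{equation}\label{eq:upper}
\rb(A\otimes A)=O\bigl(q^{h^2+4\omega}\bigr).
\end{equation}
Since $t$, $w$ and $\ell$ do not depend on $h$, we can fix $h$ so large that
\[
\frac{h^2+4\omega}{d+1}\leq\frac{1+4\ell(w+1)/h}{1-3/t}<1+\varepsilon .
\]
By (\ref{eq:lower}) and (\ref{eq:upper}), the matrix $A$ has the required
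property for all large $q$, and $\rp(A)\to\infty$ as $q\to\infty$.
\Qed

For a Boolean function $\varphi$ with communication matrix $A$, let
$U(\varphi)=\lceil\log_2\rb(A)\rceil$ be its unambiguous communication
complexity, and let $\varphi\wedge\varphi$ be the AND of two independent
instances. Letting $\varepsilon\to0$ and using $\rp\leq\rb$, we obtain the
following.

\begin{corollary}\label{cor:sum}
There is a sequence of 0/1 matrices $A$ of unbounded nonnegative rank with
\[
\rb(A\otimes A)=\rb(A)^{1+o(1)}\quad\mbox{and}\quad
\rp(A\otimes A)=\rp(A)^{1+o(1)}.
\]
The corresponding total functions satisfy
$U(\varphi\wedge\varphi)=(1+o(1))\,U(\varphi)$.
\Qed
\end{corollary}

If we allow real coefficients and matrices that are not 0/1, then a single
complemented factor suffices for any fixed number of copies.

\begin{theorem}\label{th:many}
For every integer $k\geq2$ and every $\varepsilon>0$, there are matrices $M$
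with entries in $\{k-1,k\}$ and of arbitrarily large nonnegative rank
such that
\[
\rp(M^{\otimes k})\leq\rp(M)^{1+\varepsilon}.
\]
In particular, the nonnegative rank is not bounded by any polynomial in the
asymptotic nonnegative rank.
\end{theorem}

\proof
We keep the notation of the preceding proof, but take
$\ell=t\lceil\log_2k\rceil$, so that $\kappa>k$.
Let $g=k-G$ and $M=M_q(g)$.
Then $\langle\mu^{\otimes\ell},g\rangle=k-\kappa<0$, so
$\rp(M)=\Omega((q/\log q)^{d+1})$ by Lemma \ref{lem:lift}(ii).

For the upper bound, let $e_a$ be the elementary symmetric polynomial of
degree $a$ in $z_1,\ldots,z_k$, with $e_0=1$ and $e_{k+1}=0$. For
$0\leq a\leq k$ put
\[
r_a=\sum_{|S|=a}\ \sum_{i\notin S}\ \bar z_i\prod_{j\in S}z_j
=(k-a)e_a-(a+1)e_{a+1},
\]
where $S$ ranges over subsets of $[k]$ and $i$ over $[k]\setminus S$.
Pairing consecutive degrees, we get
\begin{eqnarray*}
\prod_{i=1}^k\Bigl(1-\frac{z_i}{k}\Bigr)
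&=&\sum_{a\ \mathrm{even}}k^{-a}\Bigl(e_a-\frac{e_{a+1}}{k}\Bigr)\\
&=&\sum_{a\ \mathrm{even}}k^{-a}
\left[\frac{r_a}{k(a+1)}+\Bigl(1-\frac{k-a}{k(a+1)}\Bigr)e_a\right],
\end{eqnarray*}
where $0\leq a\leq k$ in both sums.
All coefficients in the last line are nonnegative, and each product in
$r_a$ or $e_a$ has at most one complemented factor.
Substitute copies of $G$ on disjoint coordinates for $z_1,\ldots,z_k$ and
use (\ref{eq:first}).
This shows that $g^{\otimes k}$ is a nonnegative combination of terms of
width at most $h^2+k\omega$. Hence
$\rp(M^{\otimes k})=O(q^{h^2+k\omega})$.
As before, $(h^2+k\omega)/(d+1)<1+\varepsilon$ for large $h$, and the
inequality follows for all large $q$.

The asymptotic nonnegative rank of $M$ is at most
$\rp(M)^{(1+\varepsilon)/k}$. Since $k$ is arbitrary, the last statement
follows.
\Qed

\section{Concluding Remarks}
We have determined how far the binary and nonnegative ranks can be from
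multiplicative on a Kronecker square.
For $\rho\in\{\rb,\rp\}$,
\[
\liminf_{\rho(A)\to\infty}\frac{\log\rho(A\otimes A)}{\log\rho(A)}=1 .
\]
We did not try to optimize the $o(1)$ term in Corollary \ref{cor:sum}.

For three or more factors our result is complete only for the nonnegative
rank. The proof of Theorem \ref{th:many} uses fractional coefficients, and
its matrices are not 0/1.
Theorem \ref{th:main} shows that $\inf_k\rb(A^{\otimes k})^{1/k}$ can be as
small as $\rb(A)^{1/2+o(1)}$.
We leave open whether the binary rank is bounded by a polynomial in this
quantity.

\end{document}
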